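\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathfrak{K}}
\newcommand{\sys}{\operatorname{sys}}

\begin{document}

\title{The systole of the planar restricted 3-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Restricted 3-body problem, retrograde orbit, systole, convexity}
\maketitle

\begin{abstract}
We prove that, for every mass ratio and every energy below the first Lagrange value, every periodic orbit of least action near either primary is retrograde. We characterize this action by a minimax principle and bound it explicitly from both sides. The same results hold for Hill's lunar problem. The proof rests on a partial convexity of the Levi-Civita Hamiltonian which persists where the energy surface itself is no longer convex.
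\end{abstract}

\section{Introduction}

We work in a frame that rotates counterclockwise with the primaries. One of them has mass $m=1-\mu$ and sits at $0\in\C$. The other has mass $\mu\in(0,1)$ and sits at $1$. Write $\langle a,b\rangle=\operatorname{Re}(\bar ab)$, $a\times b=\operatorname{Im}(\bar ab)$ and $q=q_1+iq_2=re^{i\vartheta}$. The third body is governed by
\[
H(q,p)=\frac12|p|^2-\langle p,i(q-\mu)\rangle-\frac{m}{|q|}-\frac{\mu}{|q-1|}\;.
\]
On the level $H=-c$ its equations of motion are
\begin{equation}\label{eq:q}
\ddot q=-2i\dot q+\nabla W(q),\qquad \tfrac12|\dot q|^2=W(q),
\end{equation}
where
\[
W(q)=\frac m{|q|}+\frac{\mu}{|q-1|}+\frac12|q-\mu|^2-c\;.
\]
Let $d\in(0,1)$ be the position of the Lagrange point $L_1$. We assume throughout that $-c<H(L_1)$, that is, $W(d)<0$. The component of Hill's region around the origin is then
\[
\K=\{0\}\cup\{q: 0<|q|\le d,\ W(q)\ge0\}\;.
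\]
Since $\mu$ is arbitrary, this covers both primaries. \emph{Hill's lunar problem} is the system \eqref{eq:q} with $m=1$, $W=1/|q|+\frac32q_1^2-c$ and $d=3^{-1/3}$. Here $W(d)<0$ means $c>3^{4/3}/2$. All statements and proofs below apply to this system as well.

In the Levi-Civita variables $q=z^2$, $dt=2|z|^2d\tau$, equation \eqref{eq:q} becomes
\begin{equation}\label{eq:z}
z''=\nabla V(z)-4i|z|^2z',\qquad \tfrac12|z'|^2=V(z),\qquad V(z):=|z|^2W(z^2).
\end{equation}
This system is analytic across $z=0$. A \emph{periodic orbit} is a solution of \eqref{eq:z} over $\K$ with $z(\tau+T)=\pm z(\tau)$ for some $T>0$. Collisions are allowed. Its \emph{action} is $\oint\langle p,dq\rangle$, which is its period as a Reeb orbit of the contact form of \cite{AFKP} on $\mathbb RP^3$. The \emph{systole} $\sys$ is the infimum of the actions of all periodic orbits, contractible or not.

\begin{definition}
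A periodic orbit is \emph{retrograde} if it has no collision and, during one minimal period, $q$ describes a smooth simple closed curve running clockwise around the primary at $0$.
\end{definition}

Our main result identifies the orbits which realize the systole.

\begin{theorem}\label{thm:main}
For every $\mu\in(0,1)$ and every energy below $H(L_1)$, the systole is attained, and every periodic orbit which attains it is retrograde. The same is true in Hill's lunar problem below the critical energy.
\end{theorem}

Thus direct orbits, collision orbits and contractible orbits all have strictly larger action. We can also locate the systole. Put $b=c-\mu-\frac12\mu^2$, or $b=c$ in Hill's problem, and let $\overline W(r)$ be the mean value of $W$ on the circle $|q|=r$.

\begin{theorem}\label{thm:bounds}
Under the same assumptions,
\[
\max_{0\le r\le m/b}\Big(\sqrt{2r(m-br)}-r^2\Big)\;\le\;\frac{\sys}{2\pi}\;\le\;\sup_{0<r<d,\ \overline W(r)\ge0}\Big(r\sqrt{2\overline W(r)}-r^2\Big).
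\]
\end{theorem}

In Hill's problem, as the energy tends to the critical value, the two bounds on $\sys$ tend to approximately $2.746$ and $2.759$.

The proofs of both theorems share a feature with the work of Albers, Fish, Frauenfelder, Hofer and van Koert \cite{AFFHK}: an elementary convexity estimate in Levi-Civita coordinates can take the place of a perturbation argument. Convexity of the whole energy surface is not available to us, since it fails for some parameters \cite[Appendix A]{AFFHK}. We show that a convexity property along rays, and an accompanying estimate in the two coordinate directions of the $z$-plane, hold for all parameters. They lead to the following variational principle.

\begin{definition}
A \emph{loop} is a closed curve $\gamma=z^2$, where $z:[0,1]\to\C$ is Lipschitz and non-constant, with $z(1)=\pm z(0)$. It is \emph{odd} if $z$ can be chosen with $z(1)=-z(0)$. Equivalently, $\gamma$ passes through $0$ or has odd winding number about $0$. For a loop in $\K$ put
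\[
S(\gamma)=\int_\gamma\Big(\sqrt{2W}\,|dq|+q\times dq\Big)=2\int_z\Big(\sqrt{2V}\,|dz|+|z|^2z\times dz\Big).
\]
For an arbitrary loop put $\gamma_s=\sqrt s\,\gamma$ and
\[
M(\gamma)=\max\{S(\gamma_s): s>0,\ \gamma_s\subset\K\}\;.
\]
\end{definition}

\begin{proposition}\label{prop:minimax}
We have $\sys=\min\{M(\gamma):\gamma\text{ is an odd loop}\}$. Up to dilation and reparametrization, the minimizers are exactly the periodic orbits of least action.
\end{proposition}

Theorem \ref{thm:main} then follows by cutting and reassembling a minimizer.

\begin{remark}
We do not prove that the orbit of least action is unique, or that it is symmetric with respect to the axis through the primaries. Whenever there is only one retrograde orbit, Theorem \ref{thm:main} says that it is the unique orbit of least action.
\end{remark}

\section{History, known results and open questions}

Birkhoff \cite{B} constructed a retrograde orbit below the first critical value by a shooting argument. He proposed it as the boundary of a disk-like global surface of section. Hofer, Wysocki and Zehnder \cite{HWZ} proved that strictly convex energy surfaces in $\mathbb R^4$ carry such sections. In \cite{AFFHK} convexity was verified near the primary at $0$ for $c>\frac32$ and $\mu$ close to $1$, depending on $c$. Joung and van Koert \cite{JK} obtained computer-assisted results on symmetric orbits and convexity in further ranges. Liu and Salom\~ao proved Birkhoff's conjecture for nearly equal masses \cite{LS1}, for Hill's problem \cite{LS2}, and for small mass ratios \cite{LS3}.

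The least action is another basic quantity. On the boundary of a convex domain it is a symplectic capacity, and in $\mathbb R^4$ the orbits attaining it bound disk-like global surfaces of section, by Abbondandolo, Edtmair and Kang \cite{AEK}. This does not say which orbit of the 3-body problem is the shortest. In the integrable case $\mu=0$ all periodic orbits are known \cite{AFFK}, and the retrograde circle has the least action. It is natural to expect the same for $\mu>0$; see \cite{FK} for the background. For Hill's problem, Lee proved fiberwise convexity \cite{L1} and estimated the action spectrum by comparison with the rotating Kepler problem \cite{L2}. In \cite{L2} he raised the problem of bounding the systole of the restricted 3-body problem. Theorem \ref{thm:bounds} gives such bounds. To our knowledge, the orbit of least action had not been identified away from the integrable case and its small perturbations.

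Several of our tools have a long history. Maximizing along rays and then minimizing is Nehari's method \cite{N}. Reorienting pieces of a curve to lower a magnetic action goes back to Taimanov \cite{T}. Estimates of $W$ on the disk $|q|\le d$ are central in \cite{AFKP}. Proposition \ref{prop:syzygy} is in the spirit of the differential inequalities of \cite{B}. It refines the known fact, studied by Birkhoff and by Nicholls, that periodic orbits in $\K$ meet the axis through the primaries.

The energy surface of \eqref{eq:z} is a centrally symmetric 3-sphere. When it is convex, one of its closed characteristics of least action is centrally symmetric \cite{AK}. In that case Theorem \ref{thm:main} shows that the capacity is realized by a doubly covered retrograde orbit. We leave the following open.

\begin{question}
Is the orbit of least action unique for all $\mu$ and all energies below $H(L_1)$? Does its double cover have the least action on the 3-sphere also when the latter is not convex?
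\end{question}

\section{Partial convexity of the planar restricted 3-body problem}

Let $\rho=|q-1|$ and let $P_n$ be the Legendre polynomials. For $r<1$ we have
\[
W=\frac mr-b+\frac{r^2}2+\Phi,\qquad \Phi=\mu\Big(\frac1\rho-1-q_1\Big)=\mu\sum_{n\ge2}r^nP_n(\cos\vartheta)\;.
\]
In Hill's problem the first formula holds with $\Phi=r^2P_2(\cos\vartheta)=\frac12(3q_1^2-r^2)$. Let $\chi(r)$ be the value of $\Phi$ at $\vartheta=0$, so that $\chi=\mu r^2/(1-r)$ or $\chi=r^2$. This function is increasing and convex. Since $|P_n|\le1$ we have $\Phi\le\chi(r)$. In particular $W\le W(d)<0$ on the circle $r=d$.

Write $z=x+iy$, $\xi=x^2$ and $\eta=y^2$. Then $r=\xi+\eta$ and $q_1=\xi-\eta$, and
\[
V=m-br+\tfrac12r^3+r\Phi
\]
is a smooth function of $(\xi,\eta)$.

\begin{proposition}\label{prop:convex}
The following hold on $\K$.
\begin{enumerate}
\item Both $V_\xi$ and $V_\eta$ are less than $-\frac43\sqrt{2rV}$.
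\item On each ray from the origin, $f=r\sqrt{2W}$ is a strictly concave function of $u=r^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) From $\rho^2=1-2q_1+r^2$ and $1-r\le\rho\le1+r$ we get
\begin{align*}
\Phi_\xi&=\mu\Big(\frac{1-r}{\rho^3}-1\Big)\le\mu\Big(\frac1{(1-r)^2}-1\Big)=\chi'(r),\\
\Phi_\eta&=\mu\Big(1-\frac{1+r}{\rho^3}\Big)\le\mu\Big(1-\frac1{(1+r)^2}\Big)\le2\mu r\le\chi'(r).
\end{align*}
In Hill's problem the two derivatives are $\pm3q_1-r$, and these are again at most $\chi'(r)$. Put $\delta=d-r$, which is positive on $\K$. Convexity of $\chi$ gives
\[
r\Phi+\delta\,(r\Phi)_\xi=d\,\Phi+\delta r\,\Phi_\xi\le d\big(\chi(r)+\delta\chi'(r)\big)\le d\,\chi(d).
\]
Moreover $\frac12r^3+\frac32r^2\delta+\frac89r\delta^2\le\frac12d^3$. Adding up, we find
\[
V+\delta V_\xi+\tfrac89r\delta^2\le m-bd+\tfrac12d^3+d\,\chi(d)=d\,W(d)<0\;.
\]
Hence $-V_\xi>V/\delta+\frac89r\delta\ge\frac43\sqrt{2rV}$. The argument for $V_\eta$ is identical.

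It follows that $V$ decreases strictly along each ray as long as it is nonnegative. So $\K$ is star-shaped and $\partial_rW<0$ on $\partial\K$.

(2) Along a ray the function $g=r^2W$ has the form
\[
g(u)=mu^{1/2}-bu+\tfrac12u^2+\sum_{n\ge2}a_nP_n(\cos\vartheta)\,u^{1+n/2},\qquad a_n\ge0\;.
\]
Consider the second order Taylor polynomial of $u^k$ at $u\in(0,d^2)$, evaluated at $d^2$. For $k=\frac12$ and for $k\ge2$ it is at most $d^{2k}$, because the third derivative is nonnegative. For $k\ge2$ it is also nonnegative. Using $|P_n|\le 1$ we conclude that
\[
g(u)+g'(u)(d^2-u)+\tfrac12g''(u)(d^2-u)^2\le d^2\,W(d)<0\;.
\]
If $g(u)>0$, the polynomial $t\mapsto g+g't+\frac12g''t^2$ therefore takes both signs, so $g'^2>2gg''$. This is the inequality $(\sqrt g)''<0$.
\end{proof}

We record one more consequence of part (1). If $0<x<\hat x$ and $(\hat x+iy)^2\in\K$, then
\begin{equation}\label{eq:mono}
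(x+iy)^2\in\K\quad\text{and}\quad V(x+iy)>V(\hat x+iy).
\end{equation}
The same holds with the roles of $x$ and $y$ exchanged.

\begin{proposition}\label{prop:syzygy}
Every periodic orbit meets both closed half-axes $(-\infty,0]$ and $[0,\infty)$ of the $q$-plane.
\end{proposition}

\begin{proof}
Let $\Pi=z'+\frac{4i}3|z|^2z$. Since $(|z|^2z)'=3|z|^2z'-2i(z\times z')z$, equation \eqref{eq:z} gives $\Pi'=\nabla V+\frac83(z\times z')z$. In components,
\[
\operatorname{Re}\Pi'=2x\big(V_\xi+\tfrac43z\times z'\big),\qquad \operatorname{Im}\Pi'=2y\big(V_\eta+\tfrac43z\times z'\big).
\]
We have $|z\times z'|\le\sqrt{2rV}$, so both brackets are negative by Proposition \ref{prop:convex}. The function $\Pi$ is periodic. Hence both $x$ and $y$ must vanish somewhere.
\end{proof}

\section{The minimax principle}

For a loop $\gamma$, the condition $\gamma_s\subset\K$ defines an interval $(0,s_{\max}]$. On this interval
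\begin{equation}\label{eq:S}
S(\gamma_s)=\int_\gamma f(su,\vartheta)\frac{|dq|}{|q|}+s\int_\gamma q\times dq\;.
\end{equation}
This function of $s$ is strictly concave by Proposition \ref{prop:convex}. As $s\to0$ it is asymptotic to a positive multiple of $s^{1/4}$. It therefore has a unique maximum point $s(\gamma)$, and it is positive on $(0,s(\gamma)]$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If $\gamma$ is the projection of a periodic orbit, then $s(\gamma)=1$ and the action of the orbit is $S(\gamma)=M(\gamma)$.
\item If $\gamma$ is the concatenation of two loops $\alpha$ and $\beta$, then $M(\gamma)>\min\{M(\alpha),M(\beta)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $p=\dot q+i(q-\mu)$ (with $\mu$ omitted in Hill's problem) and $|\dot q|=\sqrt{2W}$, the action equals $S(\gamma)$. By concavity and monotone convergence we may differentiate \eqref{eq:S} from the left at $s=1$ under the integral sign. Using \eqref{eq:q}, the derivative is
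\begin{equation}\label{eq:virial}
\int\big(W+\tfrac12r\,\partial_rW+q\times\dot q\big)\,dt=\frac12\int\frac d{dt}\langle q,\dot q\rangle\,dt=0\;.
\end{equation}
Here $\langle q,\dot q\rangle=\langle z,z'\rangle$ is continuous through collisions. By concavity, $s=1$ is the maximum point.

(2) Suppose $s=s(\alpha)\le s(\beta)$. Then $\beta_s\subset\K$ and $S(\beta_s)>0$. Hence $M(\gamma)\ge S(\alpha_s)+S(\beta_s)>M(\alpha)$.
\end{proof}

Let $A$ be the infimum of $M$ over all odd loops.

\begin{lemma}\label{lem:exist}
The infimum $A$ is positive and is attained. If $\gamma=z^2$ is a minimizer with $z(1)=-z(0)$ and $s(\gamma)=1$, then the antiperiodic extension of $z$ is a reparametrized solution of \eqref{eq:z}.
\end{lemma}

\begin{proof}
\emph{Existence.} As $M$ is invariant under dilations, we may consider odd loops with $s_{\max}=1$. Their lifts $z$ have Euclidean length bounded below, since they join $z_0$ to $-z_0$ for some $z_0^2\in\partial\K$. Fix $s_0>0$ so small that $\sqrt{2V}-|z|^3$ has a positive lower bound over $\sqrt{s_0}\,\K$. Then $M(\gamma)\ge S(\gamma_{s_0})$ is at least a fixed positive multiple of the length of $z$. So $A>0$, and the lifts of a minimizing sequence have bounded length.

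Parametrize these lifts with constant speed. A subsequence converges uniformly, with weak$^*$ convergent derivatives. The limit defines an odd loop with $s_{\max}=1$. For each $s\le1$ the length term of $S(\gamma_s)$ is lower semicontinuous under this convergence, and the other term is continuous. Hence the limit is a minimizer.

\emph{Regularity.} Let $\gamma$ be as in the statement, with $z$ parametrized with constant speed. Let $Z$ be the set of parameters at which $\gamma$ lies on $\partial\K$. For $s<1$ close to $1$ we have $f(su,\vartheta)\ge sf(u,\vartheta)$ on $\K$, by concavity. On $\partial\K$ we have $f(su,\vartheta)\ge c_1\sqrt{1-s}$ with $c_1>0$, because $\partial_rW<0$ there. If $Z$ had positive measure, we would get
\[
S(\gamma_s)-S(\gamma)\ge c_2\sqrt{1-s}-c_3(1-s)>0
\]
for $s$ close to $1$, with some $c_2>0$. This contradicts $s(\gamma)=1$. So $Z$ has measure zero.

Let $v$ be smooth and antiperiodic with support disjoint from $Z$, and put $\gamma^\epsilon=(z+\epsilon v)^2$. If $Z\neq\emptyset$, then $s_{\max}(\gamma^\epsilon)=1$ for small $\epsilon$. Otherwise $s_{\max}(\gamma^\epsilon)$ is bounded below by a constant greater than $1$. In both cases strict concavity gives $s_\epsilon:=s(\gamma^\epsilon)\to1$. Uniformly for admissible $s$ near $1$ we have
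\[
S(\gamma^\epsilon_s)=S(\gamma_s)+\epsilon D(s)+O(\epsilon^2),
\]
where the first variation $D$ is continuous in $s$. Taking $s=s_\epsilon$ we obtain
\[
A\le M(\gamma^\epsilon)\le A+\epsilon D(1)+o(\epsilon).
\]
Thus $D(1)=0$. Outside $Z$ the curve $z$ is therefore a weak solution of the Euler--Lagrange equation of $S$. It has constant speed and $V>0$ there, so it is smooth. By Maupertuis' principle it solves \eqref{eq:z} in the time $\tau$ defined by $d\tau=|dz|/\sqrt{2V}$.

It remains to treat $Z\ne\emptyset$. Along solutions, $(V\circ z)''=|\nabla V|^2+O(\sqrt V)$. This is bounded below by a positive constant in a collar $\{0\le V\le\epsilon_0\}$ of the boundary. Consequently the solution on each component of the complement of $Z$ reaches the boundary at both ends in finite time, and it does so with zero velocity. It must also leave the collar in between, so its length is bounded below. Hence there are finitely many such arcs per period, and $Z$ is discrete. Consecutive arcs meet with the same position and zero velocity, so together they form a solution.
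\end{proof}

To compare $A$ with the action of the remaining orbits we need two observations. First, by \eqref{eq:q} the signed curvature of an orbit is
\begin{equation}\label{eq:curv}
\kappa=\frac{\partial_nW}{2W}-\frac2{\sqrt{2W}}\;,
\end{equation}
where $n$ is the left unit normal. If two branches of orbits are tangent and have opposite directions, their curvatures thus have a negative sum.

Second, a periodic orbit traversed over its minimal period has only finitely many pairs of distinct parameters with the same position $q$. Indeed, these pairs form a relatively compact semianalytic set. If it were infinite it would contain an arc, and two subarcs of the orbit would coincide. For equal directions this contradicts the minimality of the period, and for opposite directions it contradicts \eqref{eq:curv}.

We say that a loop $\hat\gamma$ \emph{improves} $\gamma$ if, for every $s$ with $\hat\gamma_s\subset\K$, we have $\gamma_s\subset\K$ and $S(\hat\gamma_s)<S(\gamma_s)$. In this case $M(\hat\gamma)<M(\gamma)$.

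\begin{lemma}\label{lem:even}
Let $\gamma$ be a loop which is not odd. Then $M(\gamma)>A$ in each of the following cases.
\begin{enumerate}
\item The winding number of $\gamma$ about $0$ is not zero.
\item The loop $\gamma$ meets both half-axes and has finitely many self-intersections.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The lift $z$ is a closed curve with nonzero winding number about $0$. Suppose that it is disjoint from $-z$. Then a point of $-z$ of largest modulus lies in the unbounded component of the complement of $z$. A point of smallest modulus lies in the component of $0$. These components are different, which is impossible because $-z$ is connected. So $z(t_2)=-z(t_1)$ for some $t_1,t_2$, and $\gamma$ is a concatenation of two odd loops. Now apply Lemma \ref{lem:basic}(2).

(2) We may assume that the winding number is zero. A continuous choice of $\vartheta$ along $\gamma$ is then periodic, and its range contains two consecutive multiples of $\pi$. So $\gamma$ contains an arc $\alpha$ on which $\vartheta$ goes from $k\pi$ to $(k+1)\pi$ and stays strictly between these values. Erasing closed subarcs in chronological order, we write $\alpha$ as a simple arc $\alpha_0$ with finitely many closed subarcs inserted. The arc $\alpha_0$ and a segment of the real axis bound a region counterclockwise. Hence $\int_{\alpha_0}q\times dq>0$.

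Reverse the direction of each inserted subarc, and then replace all of $\alpha$ by its complex conjugate. The resulting loop $\hat\gamma$ has winding number $-1$. Since $W(\bar q)=W(q)$, neither $s_{\max}$ nor the length term in \eqref{eq:S} changes. The integral of $q\times dq$ is unchanged on the inserted subarcs and changes sign on $\alpha_0$. Thus $\hat\gamma$ improves $\gamma$, and $M(\gamma)>M(\hat\gamma)\ge A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:minimax}]
Let $\gamma$ be the projection of a periodic orbit over its minimal period. Its action is $M(\gamma)$ by Lemma \ref{lem:basic}. If $\gamma$ is odd, this is at least $A$. Otherwise it is greater than $A$, by Proposition \ref{prop:syzygy} and Lemma \ref{lem:even}. Iterates have still larger action. On the other hand, Lemma \ref{lem:exist} provides a minimizer, and shows that every minimizer is a dilate of a periodic orbit of action $A$.
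\end{proof}

\section{Orbits of least action are retrograde}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The systole is attained by Proposition \ref{prop:minimax}. Let $\gamma$ be the projection of an orbit of least action, over its minimal period. It is an odd loop with $M(\gamma)=A$, so no odd loop improves it. Its trace is a finite connected planar graph, each edge of which is traversed once. For a closed curve $\beta$ we denote by $w_\beta(q)$ its winding number about $q\notin\beta$. Across an edge of $\beta$, the value of $w_\beta$ on the left exceeds the value on the right by $1$.

\smallskip
\emph{Step 1: If $\beta$ is $\gamma$ or a closed subarc of $\gamma$, then $w_\beta\le0$.}
Suppose that $U=\{w_\beta>0\}$ is not empty. Its oriented boundary consists of edges of $\beta$, and at each vertex equally many of them arrive and leave. Reverse these edges. The graph remains connected and balanced, so it has an Eulerian circuit $\hat\gamma$. This loop is odd: either it passes through $0$, or its winding number about $0$ differs from that of $\gamma$ by $0$ or $2$. Moreover $S(\hat\gamma_s)=S(\gamma_s)-4s\operatorname{area}(U)$. So $\hat\gamma$ improves $\gamma$, a contradiction.

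\smallskip
\emph{Step 2: There is no collision.}
Two collisions in one period would split $\gamma$ into two odd loops, contrary to Lemma \ref{lem:basic}(2). Suppose there is exactly one, at $\tau=0$. Since $V=m-b|z|^2+O(|z|^6)$, equation \eqref{eq:z} gives $(z\times z'+|z|^4)'=z\times\nabla V=O(\tau^6)$. Hence $z\times z'<0$ for small $\tau\ne0$. The two branches of $\gamma$ at $0$ have the same limiting value of $\vartheta$, and $\vartheta$ decreases along both. They therefore bound a thin horn which lies to the left of $\gamma$. By Step 1, $w_\gamma\le-1$ near $0$ outside the horn.

Replace the part of $\gamma$ in the disk $|q|\le\epsilon$ by the short arc of the circle $|q|=\epsilon$ across the horn. The new loop $\hat\gamma$ has nonzero winding number about $0$. So $M(\hat\gamma)\ge A$, by the definition of $A$ or by Lemma \ref{lem:even}(1). In the $z$-plane we have removed length at least $2\sqrt\epsilon$ and added length $o(\sqrt\epsilon)$. The integral of $q\times dq$ has changed by $O(\epsilon^2)$. Uniformly in $s\le s_{\max}$ this gives
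\[
S(\hat\gamma_s)-S(\gamma_s)\le-\big(4\sqrt{2m}+o(1)\big)s^{1/4}\sqrt\epsilon\;.
\]
For small $\epsilon$ the loop $\hat\gamma$ has the same $s_{\max}$ and improves $\gamma$. This is a contradiction.

\smallskip
\emph{Step 3: There is no triple point.}
Different visits to the same point have different velocities, because the period is minimal. In particular, multiple points lie in the interior of $\K$. A point visited three times would cut $\gamma$ into three loops. Exchanging the order of two of them would produce a minimizer with a corner, which Lemma \ref{lem:exist} excludes.

\smallskip
\emph{Step 4: There is no double point.}
A double point $P$ splits $\gamma$ into an odd loop $\alpha$ and a loop $\beta$ of even winding number. We first find a point $q_0$ near $P$ with
\begin{equation}\label{eq:both}
w_\alpha(q_0)\le-1\quad\text{and}\quad w_\beta(q_0)\le-1\;.
\end{equation}
By Step 1 it is enough to find a sector at $P$ which lies to the right of both loops. If the branches of $\gamma$ cross transversally, one loop turns right at $P$ and the other turns left. The sector enclosed by the right turn then has this property. Otherwise the branches are tangent with opposite directions. By \eqref{eq:curv} they bound two thin horns, which lie to the left of both branches. Near $P$, each of $\alpha$ and $\beta$ has one horn on its left and everything else on its right. This proves \eqref{eq:both}.

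If $\beta$ met both half-axes, Lemmas \ref{lem:even} and \ref{lem:basic}(2) would give $M(\gamma)>A$. So $\beta$ has a closed lift $\zeta$ lying in $\{x>0\}$ or in $\{y>0\}$. We treat the first case, the second being the same. Let $\Gamma$ be the closed, centrally symmetric lift of $\alpha$ traversed twice. For $z$ in the half-plane $\{x>0\}$ we have $w_\zeta(z)=w_\beta(z^2)\le0$ and $w_\Gamma(z)=w_\alpha(z^2)$. By \eqref{eq:both}, the square root $z_0$ of $q_0$ in this half-plane is enclosed by both $\zeta$ and $\Gamma$. The horizontal line through $z_0$ therefore meets $\zeta$ to the left of $z_0$ and $\Gamma$ to the right of it. Hence $\zeta+t$ meets $\Gamma$ for some $t>0$.

Insert the loop $(\zeta+t)^2$ into $\alpha$ at a common point. We obtain an odd loop $\hat\gamma$. By \eqref{eq:mono}, if $\hat\gamma_s\subset\K$, then $\gamma_s\subset\K$ and the length term of $S(\hat\gamma_s)$ is strictly smaller than that of $S(\gamma_s)$. The other term does not increase, because
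\[
\int_{\zeta+t}|z|^2z\times dz=4\iint w_\zeta(z)\,|z+t|^2\,dx\,dy\le4\iint w_\zeta(z)\,|z|^2\,dx\,dy=\int_\zeta|z|^2z\times dz\;.
\]
So $\hat\gamma$ improves $\gamma$, a contradiction.

\smallskip
\emph{Step 5: The velocity does not vanish.}
If $z'(0)=0$, then $z_0=z(0)$ lies over $\partial\K$. With $a=\nabla V(z_0)\neq0$, equation \eqref{eq:z} gives
\[
z(\tau)=z_0+\tfrac12a\tau^2-\tfrac23i|z_0|^2a\tau^3+O(\tau^4).
\]
Thus $\gamma$ has a cusp whose horn lies to its left. The region on its right contains points outside $\K$, where $w_\gamma=0$. Then $w_\gamma=1$ in the horn, contrary to Step 1.

\smallskip
We have shown that $\gamma$ is a smooth simple closed curve avoiding $0$. Its winding number about $0$ is odd and nonpositive, hence equal to $-1$.
\end{proof}

\appendix

\section{Estimates for the systole}

\begin{proof}[Proof of Theorem \ref{thm:bounds}]
A clockwise circle of radius $r$ contained in $\K$ has $S\le2\pi\big(r(2\overline W(r))^{1/2}-r^2\big)$, by the Cauchy--Schwarz inequality. The upper bound now follows from Proposition \ref{prop:minimax}.

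For the lower bound we compare $W$ with $W_0=m/r-b$. The inequality $1/\rho\ge1-\frac12(\rho^2-1)$ gives $\Phi\ge-\frac12r^2$, and this also holds in Hill's problem. So $W\ge W_0$, and $\K$ contains the disk $\K_0=\{r\le m/b\}$. Consequently $M\ge M_0$, where $M_0$ is defined by means of $W_0$ and $\K_0$.

The proofs of Lemmas \ref{lem:basic} and \ref{lem:exist} use only three properties: star-shapedness of $\K$, the inequality $\partial_rW<0$ on $\partial\K$, and strict concavity of $f$. All three hold for $W_0$. Hence $\sys$ is at least the action $A_0$ of an antiperiodic solution $z$ of \eqref{eq:z} with $V=m-b|z|^2$.

Rescale time linearly so that $z(1)=-z(0)$. Let $\|\cdot\|$ be the norm of $L^2(0,1)$, and put $F=\int q\times dq$. Consider the concave function
\[
Q(s)=2\sqrt2\,\|z'\|\big(m\sqrt s-bs\|z\|^2\big)^{1/2}+sF\;.
\]
If $T$ is the original period, then $|z'|^2=2T^2V$. Therefore $Q(1)=A_0$ and
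\[
Q'(1)=2T\big(\tfrac12m-b\|z\|^2\big)+F\;.
\]
The last expression is the left side of \eqref{eq:virial}, so it vanishes. Thus $A_0=\max Q$.

Wirtinger's inequality for antiperiodic functions gives $\|z'\|=\pi k\|z\|$ with $k\ge1$. The closed curve $z^2$ has length at most $2\|z\|\|z'\|$, so the isoperimetric inequality gives $|F|\le2\pi k^2\|z\|^4$. For $0<r\le m/b$ choose $\sqrt s=r/(k\|z\|^2)$. Then
\[
\sys\ge Q(s)\ge2\pi\Big(\sqrt{2r(km-br)}-r^2\Big)\ge2\pi\Big(\sqrt{2r(m-br)}-r^2\Big).\qedhere
\]
\end{proof}

\end{document}
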